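\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title[Furstenberg's theorem along dense sets and primes]{Furstenberg's Diophantine theorem along sets of positive density and along the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

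\begin{abstract}
Furstenberg ('67) proved that $\{2^n3^mx\}$ is dense mod 1 for every irrational $x$. We prove that this remains true when $n$ and $m$ are confined to two arbitrary sets of positive natural density, whereas positive lower density is not enough. The result holds for any two coprime bases. It comes from an inverse theorem: if a dense product set of exponents misses an arc, then a point of the orbit is exponentially close to a rational number of bounded denominator. We also prove that one of the two exponents may be restricted to the primes. These results continue work of Bergelson and Simmons ('17) and Katz ('18).
\end{abstract}
\maketitle

\section{Introduction}

Given integers $a,b\geq2$ and sets $S,T\subset\N_0=\{0,1,2,\ldots\}$, put
\[
a^Sb^T=\{a^nb^m:n\in S,\ m\in T\}.
\]
We ask how freely $S$ and $T$ can be chosen if the multiples of an irrational number by $a^Sb^T$ are to stay dense mod 1. The following terminology comes from Bergelson and Simmons \cite{BS}.

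\begin{definition}
A set $A\subset\N$ is \emph{dispersing} if $Ax=\{nx:n\in A\}$ is dense in $\T=\R/\Z$ for all irrational $x$. It is \emph{weakly dispersing} if the closure of $Ax$ has nonempty interior for all irrational $x$.
\end{definition}

\begin{theorem}[{\cite[Theorem IV.1]{Furstenberg}}]\label{furstenberg}
If $a,b\geq2$ are multiplicatively independent, then $a^{\N_0}b^{\N_0}$ is dispersing.
\end{theorem}

The proof rests on the invariance of the orbit closure under both multiplications, which is lost when exponents are deleted. Bergelson and Simmons \cite[\S1.2]{BS} recovered enough of it to show that $a^Sb^T$ is weakly dispersing when $S$ is syndetic (has bounded gaps) and $T$ is piecewise syndetic. For syndetic $S$ they also handled certain finite sum sets $T$, and they showed that two thick sets of exponents need not suffice. Katz \cite{Katz} found very thin dispersing sets which are products of three sequences. All of these positive results need either a set of exponents with bounded gaps or a third factor.

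One would like to replace bounded gaps by density, in both variables at once. The next example shows that the notion of density has to be chosen with care.

\begin{example}\label{example}
Let $a,b\geq2$ be distinct, let $K$ be a large integer, and let $\epsilon>0$ be small. The set
\[
S=\N\cap\bigcup_{k\geq1}[K^k,(1+\epsilon)K^k]
\]
has positive lower density. However, there is an irrational $x$ for which $0$ is the only limit point of $a^Sb^Sx$ (see the Appendix). So $a^Sb^S$ is not even weakly dispersing.
\end{example}

We will see that the failure is caused by the large-scale irregularity of $S$. No condition on its fine structure is needed.

\begin{convention}
We write $\|x\|$ for the distance from $x$ to $\Z$, $e(x)=e^{2\pi ix}$, and $u_\pm=\max(\pm u,0)$. The Lebesgue measure of $E$ is $|E|$. All constants may depend on $a$ and $b$.
\end{convention}

\subsection{Density results}

\begin{definition}
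A set $S\subset\N_0$ is \emph{evenly dense} if there is $\delta>0$ with the following property: for every $C>0$, we have $\#(S\cap[n,n+N))\geq\delta N$ whenever $N$ is large enough and $0\leq n\leq CN$.
\end{definition}

Every set of positive natural density is evenly dense, and so is every syndetic set.

\begin{theorem}\label{density}
Let $a,b\geq2$ be coprime, and let $S$ and $T$ have positive natural density, or more generally be evenly dense. Then $a^Sb^T$ is dispersing.
\end{theorem}

For instance, $\{2^n3^m:n,m\text{ squarefree}\}$ is dispersing. The sets $S,T$ may also be chosen adversarially after $x$ is known. Thus the theorem says that the set of pairs $(n,m)$ at which the orbit visits a given arc meets every product of two sets of positive density. Equidistribution of the orbit is not available for such a statement, since it fails for some Liouville numbers and is closely tied to Furstenberg's open measure conjecture for the others.

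Theorem \ref{density} is deduced from a finitary statement which is uniform in $x$.

\begin{theorem}\label{inverse}
Let $a,b\geq2$ be coprime and let $\delta>0$. There is $\eta>0$ such that for every nonempty open $U\subset\T$ there are $q,N_0\in\N$ with the following property. Let $N\geq N_0$, let $S,T\subset\{0,\ldots,N-1\}$ have at least $\delta N$ elements each, and let $x\in\T$. If $a^Sb^Tx$ misses $U$, then
\begin{equation}\label{obstruction}
\|qa^nb^mx\|\leq e^{-\eta N}\quad\text{for some }0\leq n,m<N.
\end{equation}
\end{theorem}

The obstruction \eqref{obstruction} is a real one: when it occurs, a whole square of exponents, of side proportional to $N$, sends $x$ very close to $\frac1q\Z$. For algebraic numbers it does not occur, so the behaviour in Example \ref{example} is impossible for them.

\begin{corollary}
Let $a,b\geq2$ be coprime. If $S$ has positive lower density and $T$ has positive upper density, then $a^Sb^Tx$ is dense in $\T$ for every algebraic irrational $x$.
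\end{corollary}
\begin{proof}
By Ridout's theorem \cite{Ridout}, for all $q$ and $\epsilon>0$ there is $c>0$ such that $\|qgx\|\geq cg^{-\epsilon}$ for all $g\in a^{\N_0}b^{\N_0}$. Hence \eqref{obstruction} fails for large $N$.
\end{proof}

There is also a consequence for rational points, in which the exponents need only be of logarithmic size.

\begin{corollary}
Let $a,b\geq2$ be coprime and let $\delta>0$. There is $C>0$ such that for every $\epsilon>0$ and every sufficiently large $Q$ coprime to $ab$, the following holds. If $\gcd(r,Q)=1$, $N\geq C\log Q$, and $S,T\subset\{0,\ldots,N-1\}$ have at least $\delta N$ elements each, then $a^Sb^Tr/Q$ is $\epsilon$-dense in $\T$.
\end{corollary}
\begin{proof}
Take $C=2/\eta$, apply Theorem \ref{inverse} to finitely many arcs, and note that $\|qa^nb^mr/Q\|\geq1/Q$ once $Q>q$.
\end{proof}

The main difficulty is that the orbit might spend nearly all of its time close to rational points, with $S\times T$ hidden among those times. The pairs $(n,m)$ for which $\|a^nb^my\|$ is small form disjoint triangles, a picture which also appears in \cite{Tao}. We prove a sharp packing inequality for these triangles (Proposition \ref{packing}). We then run a density increment argument through all scales to show that they cannot cover a dense product set.

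The packing inequality follows from the Subspace Theorem, in the spirit of \cite{BCZ}. It uses the weights of Faltings and W\"ustholz \cite{FW} and an argument with diagonal maps modelled on one of Evertse and Ferretti \cite{EF}. The remaining ingredient is to create entropy from two nearby orbit points and then apply Rudolph's theorem; this idea is taken from Bourgain, Lindenstrauss, Michel, and Venkatesh \cite{BLMV}. Other aspects of the zero-entropy problem are studied in the recent preprints \cite{Hochman,Nonconcentration}, which we do not use.

\subsection{Prime exponents}

If one exponent is left free, the other can be restricted to a natural set of density zero.

\begin{theorem}\label{primes}
Let $a,b\geq2$ be multiplicatively independent, and let $T$ consist of all but finitely many primes. Then $a^{\N_0}b^T$ is dispersing.
\end{theorem}

Equivalently, given an irrational $x$ and a finite block of base $a$ digits, there are infinitely many primes $p$ such that the block occurs in the fractional part of $b^px$. The proof follows the two-step scheme of \cite{Katz}, with the bounded clusters of primes found by Maynard and Tao playing the role of the third factor.

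\begin{remark}
We do not know whether both exponents can be restricted to the primes. Our proof of Theorem \ref{density} uses coprimality through the shape of the triangles, and it is ineffective. The questions about complete sets in \cite{BS} are not addressed here.
\end{remark}

{\bf Outline of the paper.} Theorems \ref{density} and \ref{inverse} are proved in Section \ref{sectiondensity}. Section \ref{sectionprimes}, which can be read independently, proves Theorem \ref{primes}. The Appendix verifies Example \ref{example}.

\section{Proofs of density results}\label{sectiondensity}

Throughout this section $a,b\geq2$ are coprime. The heart of the matter is the following statement, in which no open set appears.

\begin{maintheorem}\label{main}
For every $\delta>0$ there are $\eta,c>0$ with the following property. Let $A,B\subset\{0,\ldots,N-1\}$ have at least $\delta N$ elements each, and let $y\in\R$ satisfy $\|a^nb^my\|>e^{-\eta N}$ for all $0\leq n,m<N$. Then $\|a^nb^my\|\geq c$ for some $(n,m)\in A\times B$.
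\end{maintheorem}

The hypothesis on $y$ is open and the conclusion is closed, so we may assume that $y$ is irrational. We first describe the geometry of the problem.

All intervals are closed on the left and open on the right unless written otherwise. The \emph{triangle} with \emph{corner} $P=(X_0,Y_0)$ and \emph{size} $d>0$ is
\[
\Delta(P,d)=\{(X,Y):X\geq X_0,\ Y\geq Y_0,\ X+Y<X_0+Y_0+d\}.
\]
Its \emph{shadow} is the interval $[X_0,X_0+d)$.

Fix an irrational $y$. For $r\in\Z[1/ab]$, coprimality gives $n_r,m_r\in\N_0$ such that, for $n,m\in\N_0$, we have $a^nb^mr\in\Z$ exactly when $n\geq n_r$ and $m\geq m_r$. Put $Z_r=-\log(2|y-r|)$ and
\[
\Delta_r=\{(X,Y):X\geq n_r\log a,\ Y\geq m_r\log b,\ X+Y<Z_r\}.
\]
The nonempty sets $\Delta_r$ are the \emph{zero triangles} of $y$. They are pairwise disjoint. Indeed, if $(X,Y)\in\Delta_r\cap\Delta_{r'}$, then $r$ and $r'$ have a common denominator at most $e^{X+Y}$, while $|r-r'|<e^{-X-Y}$.

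Define the \emph{depth} $D(X,Y)$ to be $Z_r-X-Y$ on $\Delta_r$ and $0$ outside the zero triangles. At a \emph{lattice point} we have
\begin{equation}\label{latticedepth}
D(n\log a,m\log b)=-\log(2\|a^nb^my\|)\qquad(n,m\in\N_0).
\end{equation}
Suppose that $P'$ is obtained from $P\in[0,\infty)^2$ by rounding both coordinates down to a lattice point. If $P\in\Delta_r$ then $P'\in\Delta_r$, and in all cases
\begin{equation}\label{rounding}
D(P)\leq D(P')\leq D(P)+\log ab.
\end{equation}

We will use the Subspace Theorem of Schmidt and Schlickewei in the following form.

\begin{theorem}[{\cite{Schlickewei}; see also \cite{Bilu}}]\label{subspace}
Let $\Sigma$ be a finite set of places of $\Q$ containing $\infty$, let $l\geq2$, and let $\kappa>0$. For each $v\in\Sigma$ let $L_{v,1},\ldots,L_{v,l}$ be linearly independent rational linear forms in $l$ variables. Then the nonzero $\xi\in\Z^l$ with $\prod_{v,j}|L_{v,j}(\xi)|_v\leq(\max_j|\xi_j|)^{-\kappa}$ lie in finitely many proper subspaces of $\Q^l$.
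\end{theorem}

\begin{proposition}\label{packing}
For all $k\in\N$ and $\epsilon>0$ there is $L_0$, independent of $y$, with the following property. If $k$ triangles of sizes $d_1,\ldots,d_k$ lie in $k$ different zero triangles of $y$, and all lie in one triangle of size $L\geq L_0$, then
\[
d_1+\cdots+d_k\leq(1+\epsilon)L.
\]
\end{proposition}

\begin{proof}
Suppose there is a sequence of counterexamples with $L\to\infty$. In each one, let $\Delta_{r_i}$ contain the $i$th triangle, and round the corner of that triangle down to $(n_i\log a,m_i\log b)$. Multiply $y$ and all the $r_i$ by $a^{\min n_i}b^{\min m_i}$, and put $g_i=a^{n_i-\min n_j}b^{m_i-\min m_j}$. The $r_i$ are then distinct rationals with
\[
g_ir_i\in\Z,\qquad|y-r_i|\leq e^{-d_i}/g_i,\qquad\log g_i+d_i\leq L+\log ab.
\]
Let $\Sigma$ consist of $\infty$ and the primes $p\mid ab$. Pass to a subsequence along which the limits
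\[
c_\infty(i)=\lim\frac{\log g_i+d_i}L\in[0,1],\qquad c_p(i)=\lim\frac{\log|g_i|_p}L\in[-1,0]
\]
exist. By the product formula,
\begin{equation}\label{cbounds}
\sum_i\sum_{v\in\Sigma}c_v(i)\geq1+\epsilon,\qquad\sum_{v\in\Sigma}\max_ic_v(i)\leq1.
\end{equation}

Let $\mathbf r=(r_1,\ldots,r_k)$ and $V=\{\mathbf h\in\Q^k:\sum h_i=0\}$. For $\mathbf h\neq0$ put $c_v(\mathbf h)=\min\{c_v(i):h_i\neq0\}$. Every fixed nonzero $\mathbf h\in V$ satisfies
\begin{equation}\label{smallforms}
|\mathbf h\cdot\mathbf r|_v\leq e^{-(c_v(\mathbf h)+o(1))L}\qquad(v\in\Sigma).
\end{equation}
At $v=\infty$ this holds because $\mathbf h\cdot\mathbf r=\sum h_i(r_i-y)$.

Let $F_v^t$ be the span of the coordinate vectors whose index $i$ satisfies $c_v(i)\geq t$. For a subspace $W\subset V$ define
\[
\wt(W)=\sum_{v\in\Sigma}\Big(\int_{-1}^1\dim(W\cap F_v^t)\,dt-\dim W\Big).
\]
The $v$th term is the sum of $c_v(\mathbf h)$ over any basis of $W$ that contains a basis of each $W\cap F_v^t$. The function $\wt$ takes finitely many values, and
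\[
\wt(W+W')+\wt(W\cap W')\geq\wt(W)+\wt(W').
\]
Hence the subspaces of $V$ of maximal weight are closed under intersection. Let $W$ be the smallest one. By \eqref{cbounds},
\[
\wt(V)=\sum_v\Big(\sum_ic_v(i)-\max_ic_v(i)\Big)\geq\epsilon,
\]
so $W\neq0$.

We claim that $W$ is orthogonal to $\mathbf r$ for infinitely many terms of the sequence. Let $W'\subset W$ have maximal dimension among the subspaces with this property, and keep only those terms. Suppose that $l=\dim(W/W')>0$. Then $\kappa=\wt(W)-\wt(W')>0$. Choose integer vectors $\mathbf h_1,\ldots,\mathbf h_l$ forming a basis of $W$ modulo $W'$, and put
\[
\xi=g_1\cdots g_k\,(\mathbf h_1\cdot\mathbf r,\ldots,\mathbf h_l\cdot\mathbf r)\in\Z^l.
\]
The coordinates of $\xi$ are at most $e^{O(L)}$ in absolute value.

For each $v$, take a basis of $W$ containing a basis of each $W\cap F_v^t$ and of each $W'\cap F_v^t$. Its $l$ members $\mathbf h$ outside $W'$ give independent rational linear forms with $L_{v,j}(\xi)=g_1\cdots g_k\,\mathbf h\cdot\mathbf r$. By \eqref{smallforms} and the product formula,
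\[
\prod_{v,j}|L_{v,j}(\xi)|_v\leq e^{-(\kappa+o(1))L}.
\]
By Theorem \ref{subspace}, or by the product formula if $l=1$, infinitely many of the $\xi$ satisfy one nontrivial linear relation. This contradicts the maximality of $W'$ and proves the claim.

Fix one term with $\mathbf r$ orthogonal to $W$, and choose $z\in\Q$ with all $r_i+z\neq0$. The diagonal map $\tau$ with entries $r_i+z$ preserves every $F_v^t$. It also maps $W$ into $V$, since $\sum(r_i+z)h_i=0$ for $\mathbf h\in W$. Thus $\tau W$ has the same weight and dimension as $W$, and so $\tau W=W$. The eigenvalues of $\tau$ are distinct, so $W$ is spanned by coordinate vectors. But $V$ contains no coordinate vector, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We will move from a large square to smaller and smaller ones, staying out of the large zero triangles and never decreasing the product of the densities of $A$ and $B$. The difficulty is that a row may be almost covered by a chain of triangles, and $B$ may concentrate on such rows. These rows will be reached through the narrow gaps beside the triangles. If $A$ is sparse in the gaps, we gain instead by giving the gaps less weight.

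Let $R$ be an axis-parallel rectangle. If a zero triangle meets $R$, the intersection has a lower left corner $P$, and we call $\Delta(P,D(P))$ a \emph{piece} of $R$. The piece contains the intersection, and its size is the largest depth there.

A \emph{flank of width $w$} is a rectangle with sides $w$ and $4w$ lying immediately to the left of, or immediately below, a zero triangle, with one long side contained in a leg of that triangle. Consider a flank $[X_0-w,X_0)\times[Y_1,Y_1+4w)$ of the first kind. By disjointness, the base of each of its pieces stops at or before $X_0$. Therefore $D\leq w$ on the flank. Moreover all its pieces, together with the triangle $\Delta((X_0,Y_1),4w)$, lie in $\Delta((X_0-w,Y_1),5w)$. Flanks of the second kind are symmetric.

\begin{lemma}\label{scales}
For all $\eta,\theta\in(0,1/10]$ there are $M\geq16$ and $w_0$ with the following property. Let $w\geq w_0$, and let $R$ be either
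\begin{itemize}
\item[(I)] a square of side $w$ on which $D\leq w/4$, or
\item[(II)] a flank of width $w$.
\end{itemize}
Then there is $s=2^{-j}w\in[w/M,\theta w]$ such that at most $\theta w/s$ pieces of $R$ have size greater than $\eta s$. These pieces, which we call \emph{large}, have total size at most $3w$ in case (I) and at most $1.1w$ in case (II).
\end{lemma}

\begin{proof}
Choose $M$ so that $[1/M,\theta]$ contains more than $6/(\eta\theta)$ powers of $2$, and let $k=\lceil3M/\eta\rceil$. For large $w$, Proposition \ref{packing} with $\epsilon=1/50$ bounds the total size of any $k$ or fewer pieces. The bound is $1.02\cdot2.25w\leq3w$ in case (I), and $1.02\cdot5w-4w=1.1w$ in case (II). So fewer than $k$ pieces have size greater than $\eta w/M$, and their sizes $d$ obey the same total bound. Summing over the possible values of $s$ gives
\[
\sum_ss\cdot\#\{d>\eta s\}\leq\sum2d/\eta\leq6w/\eta,
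\]
so one of the terms is at most $\theta w$.
\end{proof}

Fix $\delta>0$, and let $\eta>0$ be small in terms of $\delta$. Let $M$ and $s_0$ be the constants $M$ and $w_0$ of Lemma \ref{scales} for the pair $(\eta,1/10)$. A square of side $s$ is \emph{clean} if $D\leq\eta s+s_0$ on it. The next lemma shows how to reach the rows near a zero triangle by clean squares without using any column too heavily.

\begin{lemma}\label{service}
Let $\Delta((X_0,Y_0),\ell)$ be a zero triangle. Let $H$ be an interval which is either contained in $[Y_0,Y_0+\ell)$ or equal to $[Y_0-h,Y_0)$ with $4h\leq\ell$. Then $H$ can be partitioned, up to a point, into intervals $J_i$, and there are Lipschitz functions $\chi_i\geq0$ on $\R$, such that:
\begin{itemize}
\item[(I)] $\chi_i$ is a positive multiple of $\int_{E_i}1_{[t,t+|J_i|)}\,dt$, where $[t,t+|J_i|)\times J_i$ is clean for every $t\in E_i$;
\item[(II)] $\int\chi_i\geq|J_i|/160$;
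\item[(III)] $\sum\chi_i\leq1$ and $\sum|\chi_i'(X)|\leq M/|X-X_0|$ almost everywhere.
\end{itemize}
The sums are locally finite away from $X_0$, and all the intervals $[t,t+|J_i|)$ lie within $4|H|$ of $X_0$.
\end{lemma}

\begin{proof}
We work in stages, using at each stage a flank $R$ whose width $w$ is half the previous one. If $w\geq s_0$, let $s$ and the large pieces be given by Lemma \ref{scales} with $\theta=1/10$. If $w<s_0$, let $s=w/16$ and call no piece large. In either case, a square of side $s$ in $R$ that meets no large piece is clean.

{\bf Case 1: $H\subset[Y_0,Y_0+\ell)$.} Start with $H_0=H$. Given $H_k$, let $w=|H_k|/4$ and $R=[X_0-w,X_0)\times H_k$, and cut $H_k$ into rows of height $s$. Call a row \emph{crowded} if the large pieces meeting it have total size more than $0.6w$. Any two crowded rows meet a common piece, and pieces have size at most $w$. So all crowded rows lie in an interval $H_{k+1}\subset H_k$ of length $2w$ which is a union of rows.

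The rows $J_i\subset H_k\setminus H_{k+1}$ go into the partition. For each of them, let $E_i$ be the set of $t\in[X_0-w,X_0-0.2w)$ such that $[t,t+s)\times J_i$ meets no large piece. A piece of size $d$ excludes measure at most $d+s$. Hence $|E_i|\geq0.8w-0.6w-0.1w=0.1w$.

{\bf Case 2: $H=[Y_0-h,Y_0)$.} At stage $k$ let $w=2^{-k}h$ and $R=[X_0,X_0+4w)\times[Y_0-w,Y_0)$. Cut $[Y_0-w,Y_0-w/2)$ into rows $J_i$ of height $s$. Define $E_i$ as before, now with $t\in[X_0+w,X_0+3w)$. Then $|E_i|\geq2w-1.1w-0.1w\geq0.1w$.

In both cases put $\chi_i=\frac1{16w}\int_{E_i}1_{[t,t+s)}\,dt$. Then (I) and (II) hold, and we have $\chi_i\leq s/(16w)$ and $|\chi_i'|\leq1/(16w)$. In Case 1 a stage has at most $4w/s$ rows, and its functions vanish unless $w/10\leq|X-X_0|\leq w$. Thus at most four stages contribute at any $X$. In Case 2 a stage has $w/(2s)$ rows, and its functions vanish unless $w\leq|X-X_0|\leq4w$. Thus at most three stages contribute. Since $s\geq w/M$, (III) follows.
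\end{proof}

A \emph{weight} on an interval $I$ is a positive function $\phi$ with $\sup\phi\leq4\inf\phi$, for which there is a \emph{singular point} $X^*\in\R$ such that $\phi$ is locally Lipschitz away from $X^*$ and
\[
\frac{|\phi'(X)|}{\phi(X)}\leq M\Big(\frac1{|I|}+\frac1{|X-X^*|}\Big)\quad\text{almost everywhere}.
\]
The restriction of a weight to a subinterval is again a weight.

Fix measurable sets $A,B\subset\R$. A \emph{state} is a clean square $I\times J$ together with weights $\phi$ on $I$ and $\psi$ on $J$. Its \emph{densities} are $\int_I1_A\phi/\int_I\phi$ and $\int_J1_B\psi/\int_J\psi$, and its \emph{value} is their product.

\begin{lemma}\label{step}
If $\eta$ is small enough in terms of $\delta$, there is $L_1$, independent of $y,A,B$, with the following property. For every state of side $L\geq L_1$ and value at least $\delta^2$, there is a state of side at most $L/2$ whose value is no smaller.
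\end{lemma}

\begin{proof}
Constants $C$ in this proof depend only on $\delta$. Put $\theta=\eta/(4M)$. Let $L_1$ exceed $s_0/\eta$ and the threshold $w_0$ of Lemma \ref{scales} for the pair $(\eta,\theta)$.

Suppose that $(I\times J,\phi,\psi)$ is a counterexample, with densities $\alpha,\beta\geq\delta^2$. Normalize the weights to take values in $[1/4,1]$. If a state of side at most $L/2$ has densities $\alpha+u$ and $\beta+v$, then $(\alpha+u)(\beta+v)<\alpha\beta$. As $\alpha+u$ and $\beta+v$ are at most $1$, it follows that
\begin{equation}\label{tradeoff}
u>0\ \Rightarrow\ v\leq-\delta^2u,\qquad v>0\ \Rightarrow\ u\leq-\delta^2v.
\end{equation}
For an interval $I'\subset I$ put
\[
u(I')=\frac{\int_{I'}(1_A-\alpha)\phi}{\int_{I'}\phi},
\]
and let $u^*(I')\geq u(I')$ be the supremum of the same expression over all weights on $I'$. Define $v(J')$ and $v^*(J')$ in the same way, using $B,\beta,\psi$.

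We have $D\leq2\eta L$ on $I\times J$. Apply Lemma \ref{scales} with $(\eta,\theta)$, and cut $I$ into \emph{columns} and $J$ into \emph{rows} of the resulting length $s\leq\theta L$. A \emph{cell} is the product of a column and a row. It is \emph{blocked} if it meets a large piece; otherwise it is clean. The blocked cells have total area at most
\begin{equation}\label{area}
\sum_{\text{large}}(d+2s)^2\leq(2\eta L+2s)(3L+2\theta L)\leq12\eta L^2.
\end{equation}
A row or column is \emph{heavy} if more than nine tenths of its cells are blocked. A large piece $\Delta((X,Y),d)$ \emph{obstructs} a row $J'$ if $d\geq4s$ and $J'\subset(Y-s,Y+d)$.

\begin{claim}\label{clusters}
The heavy rows are covered by at most seven disjoint intervals $H$, called \emph{clusters}. Each is a union of rows and has length at most $3\eta L$. For each of them, the shadows of the pieces obstructing all rows of $H$ cover a set of measure at least $0.4L$.
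\end{claim}

\begin{proof}
A large piece that does not obstruct a row meets at most five of its cells. One that does meets cells extending at most $2s$ in total beyond its shadow. So the shadows of the pieces obstructing a heavy row cover measure at least $0.9L-5\theta L\geq0.8L$.

Let $J_1$ be the lowest heavy row, and let $H_1$ be the longest run of rows starting with $J_1$ that has the shadow property in the claim. Repeat with the lowest heavy row $J_2$ above $H_1$, and so on. If a piece obstructs $J_{i+1}$ and one of $J_1,\ldots,J_i$, it obstructs every row from $J_i$ to $J_{i+1}$. By the maximality of $H_i$, the shadows of such pieces cover less than $0.4L$. So each $J_i$ is obstructed by new pieces of total size at least $0.4L$. The total size available is $3L$, so there are at most seven clusters. Finally, $|H_i|\leq2\eta L+s$.
\end{proof}

By symmetry the heavy columns are covered by clusters too. Call a row or column \emph{free} if it lies in no cluster. Summing over free columns, put
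\[
\Phi^+=\sum s\,u^*(I')_+,\qquad\Phi^-=\sum s\,u(I')_-,\qquad\Phi=\Phi^++\Phi^-.
\]
Define $\Psi^+,\Psi^-,\Psi$ in the same way for free rows.

\begin{claim}\label{excess}
Every cluster $H$ of rows satisfies $\int_H(1_B-\beta)\psi\leq C\eta\Phi$.
\end{claim}

\begin{proof}
Consider the pieces obstructing all rows of $H$. Discard those whose corner has abscissa within $14\eta L$ of an end of $I$, of the singular point of $\phi$, or of a cluster of columns. This removes only $O(\eta L)$ from the union of the shadows. Each shadow has length at most $2\eta L$. So we can select at least $1/(C\eta)$ of the remaining pieces whose abscissae are more than $26\eta L$ apart.

Fix a selected piece, and let $(X_0,Y_0)$ be the corner of its zero triangle. The piece does not start on the left edge of the square, so its abscissa is $X_0$. By the definition of obstruction, the parts of $H$ above and below $Y_0$ are each empty or as in Lemma \ref{service}. Let $H'$ be one of these parts, apply that lemma, and put $\chi=\sum_{v(J_i)>0}\chi_i$.

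If $v(J_i)>0$, then \eqref{tradeoff} gives $u([t,t+|J_i|))\leq-\delta^2v(J_i)$ for all $t\in E_i$. Hence
\[
\int(\alpha-1_A)\phi\chi_i\geq\tfrac14\delta^2v(J_i)\int\chi_i\geq\delta^2v(J_i)|J_i|/640.
\]
Summing over these $i$ gives
\begin{equation}\label{transfer}
\int_{H'}(1_B-\beta)\psi\leq C\int(\alpha-1_A)\phi\chi.
\end{equation}

A column $I'$ meeting the support of $\chi$ lies within $13\eta L$ of $X_0$. It is therefore free, and at distance at least $\eta L$ from the singular point of $\phi$. On $I'$ we have $|\phi'|/\phi\leq2M/(\eta L)\leq1/(2s)$, so $\phi$ varies there by a factor less than $2$. By (III) of Lemma \ref{service}, $\phi(1-\chi/2)$ is thus a weight on $I'$, with singular point $X_0$. Consequently
\begin{align*}
\frac12\int_{I'}(\alpha-1_A)\phi\chi
&=\int_{I'}(1_A-\alpha)\phi\Big(1-\frac\chi2\Big)+\int_{I'}(\alpha-1_A)\phi\\
&\leq s\,u^*(I')_++s\,u(I')_-.
\end{align*}
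Together with \eqref{transfer}, this bounds $\int_H(1_B-\beta)\psi$ by $C$ times the contribution to $\Phi$ of the columns within $13\eta L$ of $X_0$. These sets of columns are disjoint for different selected pieces. Averaging over the pieces proves the claim.
\end{proof}

Let $pL$ be the total length of the free columns with $u^*>0$, and let $p'L$ be that of the free rows with $v^*>0$. By \eqref{tradeoff}, the cell formed by such a column and such a row is blocked. So \eqref{area} gives $pp'\leq12\eta$.

A free column $I'$ is not heavy, so it has unblocked cells in free rows of total length at least $L/10-21\eta L\geq L/20$. If $u^*(I')>0$, each of these rows has $v\leq-\delta^2u^*(I')$. Hence $u^*(I')\leq C\Psi/L$, and therefore $\Phi^+\leq Cp\Psi$.

Next, $\int_I(1_A-\alpha)\phi=0$. Split this integral into free columns and clusters, and apply Claim \ref{excess} with the axes exchanged. This gives $\Phi^-/4\leq\Phi^++C\eta\Psi$. Combining these estimates and using symmetry,
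\[
\Phi\leq C(p+\eta)\Psi,\qquad\Psi\leq C(p'+\eta)\Phi.
\]
Since $(p+\eta)(p'+\eta)\leq15\eta$, for small $\eta$ we get $\Phi=\Psi=0$. Then $u=0$ on all free columns and $v=0$ on all free rows. An unblocked cell in a free row and a free column is now a state of value $\alpha\beta$, a contradiction.
\end{proof}

We can now prove Theorem \ref{main}, with $2\delta$ in place of $\delta$ and $\eta\log2$ in place of $\eta$. Replace $A$ by $\bigcup_{n\in A}[n\log a,(n+1)\log a)$, and treat $B$ likewise using $\log b$. The rectangle $[0,N\log a)\times[0,N\log b)$ contains a square of side $N\log\min(a,b)$ on whose sides $A$ and $B$ have density at least $\delta$. This square is clean by \eqref{latticedepth} and \eqref{rounding}.

Give it constant weights and iterate Lemma \ref{step}. We arrive at a state of positive value and side less than $L_1$. Its square contains a point of $A\times B$, and this point has depth at most $\eta L_1+s_0$. By \eqref{rounding} and \eqref{latticedepth}, the theorem holds with $c=e^{-\eta L_1-s_0}/(2ab)$. \qed

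\subsection{Proof of Theorem \ref{inverse}}

We need the following theorem of Rudolph.

\begin{theorem}[\cite{Rudolph}]\label{rudolph}
Let $a,b\geq2$ be coprime. A Borel probability measure on $\T$ which is invariant and ergodic under the semigroup generated by $\times a$ and $\times b$ either is Lebesgue measure or has zero entropy under $\times a$.
\end{theorem}

For $S\subset\N_0$ write $S-n=\{j\in\N_0:j+n\in S\}$. Call $S$ \emph{$(\rho,L)$-regular} if, for each integer $1\leq N\leq L$, at least nine tenths of the integers $n\in[0,N)$ satisfy $S\cap[n,n+\rho]\neq\emptyset$. Fix a nonempty open $U\subset\T$. Call $y\in\T$ \emph{$(\rho,L)$-exceptional} if $a^Sb^Ty$ misses $U$ for some $(\rho,L)$-regular sets $S,T$.

\begin{lemma}\label{separation}
For every $\rho\in\N$ there is $\gamma>0$ such that, for all $L$, any two $(\rho,L)$-exceptional points satisfy $\|y-y'\|\geq\gamma$ or $\|y-y'\|\leq2^{-L}$.
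\end{lemma}

\begin{proof}
Let $\Omega$ be the compact space of triples $\omega=(y,S,T)$. It carries the commuting continuous maps
\[
\sigma_a\omega=(ay,S-1,T),\qquad\sigma_b\omega=(by,S,T-1).
\]
If the lemma fails, there is a sequence of pairs $\omega,\omega'$ with $y-y'=e^{-t}$ and $t\to\infty$, such that all four sets are $(\rho,t/\log2)$-regular and both $a^Sb^Ty$ and $a^{S'}b^{T'}y'$ miss $U$.

Take $(n,m)\in\N_0^2$ uniformly at random in the band
\[
t\leq n\log a+m\log b<t+\Lambda,
\]
and consider the distribution of $(\sigma_a^n\sigma_b^m\omega,\sigma_a^n\sigma_b^m\omega')$. Let first $t\to\infty$ and then $\Lambda\to\infty$ along subsequences. We obtain a measure $\nu$ on $\Omega^2$ which is invariant under both maps and has the following properties.
\begin{itemize}
\item[(I)] The difference $y-y'$ is uniformly distributed on $\T$. Indeed, $\log a/\log b$ is irrational, so as $t\to\infty$ the quantity $\tau=n\log a+m\log b-t$ equidistributes in $[0,\Lambda]$. The distribution of $e^\tau$ mod 1 then tends to Lebesgue measure as $\Lambda\to\infty$.
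\item[(II)] Each of $S,T,S',T'$ meets $[0,\rho]$ with probability at least $0.9$. Indeed, each $n\leq t/\log a$ occurs $\Lambda/\log b+O(1)$ times in the band, larger $n$ are negligible, and the same holds for $m$ with $a$ and $b$ exchanged.
\item[(III)] The open set $\{y\in U,\ 0\in S,\ 0\in T\}$ and its primed counterpart are null.
\end{itemize}

By (I), the entropies of $y$ and $y'$ under $\times a$ add up to at least $\log a$. Assume that the entropy of $y$ is at least $\frac12\log a$. By Theorem \ref{rudolph} and ergodic decomposition, the law of $y$ is $\kappa$ times Lebesgue measure plus an invariant singular measure, with $\kappa\geq1/2$. Restrict the law of $\omega$ to those $y$ in a set of full Lebesgue measure that is null for the singular part. The result $\nu_0$ is invariant, has mass $\kappa$, and its $y$-marginal is $\kappa$ times Lebesgue measure.

Let $F$ and $G$ be the indicators of $0\in S$ and $0\in T$. By invariance, $\int FG\,d\nu_0=\nu_0(i\in S,\ j\in T)$ for all $i,j$. Hence (II) gives
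\[
(\rho+1)^2\int FG\,d\nu_0\geq0.5-0.2>0.
\]
For $h\neq0$ and any $N$, invariance also gives
\[
\int e(hy)FG\,d\nu_0=\int\frac1{N^2}\sum_{n,m<N}e(ha^nb^my)1_S(n)1_T(m)\,d\nu_0.
\]
By two applications of Cauchy--Schwarz, the fourth power of the modulus of the integrand is at most
\[
\frac1{N^4}\sum_{n,n',m,m'<N}e\big(h(a^n-a^{n'})(b^m-b^{m'})y\big).
\]
The Lebesgue integral of this expression is at most $2/N$. Therefore $\int e(hy)FG\,d\nu_0=0$ for all $h\neq0$. So $y$ is uniformly distributed under the nonzero measure $FG\,\nu_0$, contradicting (III).
\end{proof}

We now prove Theorem \ref{inverse}. Let $\eta_0$ and $c$ be given by Theorem \ref{main} for the density $\delta/5$, and put $\eta=\eta_0/2$. Suppose that the theorem fails for $U$. Then for each $k$ there are $N_k\geq k!$, sets $S_k,T_k\subset[0,N_k)$ with at least $\delta N_k$ elements each, and a point $x_k$, such that $a^{S_k}b^{T_k}x_k$ misses $U$ and
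\begin{equation}\label{notclose}
\|k!\,a^nb^mx_k\|>e^{-\eta N_k}\qquad(0\leq n,m<N_k).
\end{equation}

Along a subsequence, the distribution of $S_k-n$, with $n$ uniform in $[0,N_k)$, converges to a shift-invariant measure. By Poincar\'e recurrence, this measure gives mass at least $\delta$ to the infinite sets. The mass $\epsilon_\rho$ of the infinite sets missing $[0,\rho]$ tends to $0$ as $\rho\to\infty$. By the maximal ergodic theorem, the infinite sets which fail to be $(\rho,L)$-regular for some $L$ have mass at most $10\epsilon_\rho$. The same applies to $T_k$. Regularity is a clopen condition for fixed $\rho,L$. So there is $\rho$ such that, for each fixed $L$ and all large $k$ in the subsequence, the sets
\begin{align*}
A_k&=\{0\leq n<N_k:S_k-n\text{ is $(\rho,L)$-regular}\},\\
B_k&=\{0\leq m<N_k:T_k-m\text{ is $(\rho,L)$-regular}\}
\end{align*}
have at least $\delta N_k/2$ elements each. For $(n,m)\in A_k\times B_k$, the point $a^nb^mx_k$ is $(\rho,L)$-exceptional.

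Take $\gamma$ from Lemma \ref{separation}, and choose integers $p>\max(1,1/\gamma)$ and $h\geq4p/\delta$. Put $q=\prod_{0\leq i<j<h}(a^j-a^i)$. None of these depends on $L$, so we may fix $L$ with $qa^h2^{-L}<c$.

Cut $[0,N_k)$ into blocks of length $h$. Let $A_k'$ consist of the elements of $A_k$ in blocks containing at least $p$ elements of $A_k$. For large $k$ we have $\#A_k'\geq\delta N_k/5$. Let $(n,m)\in A_k'\times B_k$, and let $n_0$ be the start of the block of $n$. Among any $p$ points of $\T$, two are less than $\gamma$ apart. So Lemma \ref{separation} gives $i<j<h$ with $\|(a^j-a^i)a^{n_0}b^mx_k\|\leq2^{-L}$. Hence
\[
\|a^nb^mqx_k\|\leq qa^h2^{-L}<c\qquad\text{for all }(n,m)\in A_k'\times B_k.
\]
For large $k$ we have $q\mid k!$, so \eqref{notclose} gives
\[
\|a^nb^mqx_k\|>e^{-\eta N_k}/k!\geq e^{-\eta_0N_k}\qquad(0\leq n,m<N_k).
\]
These two statements contradict Theorem \ref{main} with $y=qx_k$. \qed

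\subsection{Proof of Theorem \ref{density}}

It remains to find large boxes in which the obstruction \eqref{obstruction} is absent.

\begin{lemma}\label{box}
Let $y$ be irrational and let $\eta>0$. There is $C>0$ such that for arbitrarily large $N$ there are $n_0,m_0\in[0,CN]$ with
\[
\|a^{n_0+n}b^{m_0+m}y\|>e^{-\eta N}\qquad(0\leq n,m<N).
\]
\end{lemma}

\begin{proof}
If $n_0=m_0=0$ works for arbitrarily large $N$, we are done. Otherwise \eqref{latticedepth} provides points $P=(X,Y)$ of arbitrarily large depth $d$ with $X,Y=O_\eta(d)$. Put
\[
\eta'=\min\Big(1,\frac\eta{2\log ab}\Big),\qquad k=\lceil8/\eta'\rceil,\qquad\epsilon=\frac1{3k+3},\qquad w=\epsilon d.
\]
Consider the $k$ squares of side $w$ with lower left corners $(X+3iw,\,Y+d-3iw)$, $1\leq i\leq k$. They lie just beyond the hypotenuse of the zero triangle containing $P$.

Suppose that the $i$th square contains a point $P_i$ of depth at least $\eta'w$, for every $i$. These points lie in different zero triangles. Indeed, a triangle containing $P_i$ and $P_j$ also contains their coordinatewise minimum, which for $i\neq j$ lies in $\Delta(P,d)$. The triangles $\Delta(P_i,\eta'w)$ and $\Delta(P,d)$ all lie in $\Delta(P,d+3w)$. For large $d$, Proposition \ref{packing} now gives
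\[
d+k\eta'w\leq(1+\epsilon)(d+3w)\leq d+7w,
\]
which is false.

So $D<\eta'w$ on one of the squares. This square contains an $N\times N$ array of lattice points with $N=\lfloor w/\log ab\rfloor$, at distance $O_\eta(N)$ from the origin. For large $d$, \eqref{latticedepth} gives the required bound on this array.
\end{proof}

Let $S,T$ be evenly dense with constant $\delta$, let $x$ be irrational, and let $U$ be nonempty and open. Take $\eta,q,N_0$ from Theorem \ref{inverse}, and apply Lemma \ref{box} to $y=qx$. For large $N$, both $S-n_0$ and $T-m_0$ have at least $\delta N$ elements in $[0,N)$. Moreover \eqref{obstruction} fails for the point $a^{n_0}b^{m_0}x$. By Theorem \ref{inverse}, $a^Sb^Tx$ meets $U$. \qed

\section{Proof of the result on prime exponents}\label{sectionprimes}

In this section $a$ and $b$ are only assumed to be multiplicatively independent. A finite set of integers is \emph{admissible} if it omits a residue class modulo every prime. The arithmetic input is the following.

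\begin{theorem}[{Special case of \cite[Theorem 3.4]{Maynard}}]\label{maynard}
For every $k$ there is $k'$ such that, for every admissible set $\mathcal H\subset\N$ with $k'$ elements and all large $N$, at least $cN/(\log N)^{k'}$ integers $m\in[N,2N)$ have at least $k$ primes in $m+\mathcal H$. Here $c>0$ does not depend on $N$.
\end{theorem}

We cannot choose which $k$ elements of $\mathcal H$ give primes. The next lemma lets us arrange that any $k$ of them will do. Its second-moment step is as in \cite{AlonPeres}, and its porosity step is in the spirit of \cite{Boshernitzan}. For $y\in\R^K$ and $\tau\in\R$, we regard $\tau y$ as the subset $\{\tau y_1,\ldots,\tau y_K\}$ of $\T$.

\begin{lemma}\label{generic}
Let $\epsilon>0$. There are $K,k\in\N$, a compact set $\mathcal Y\subset\R^K$, and an open set $\mathcal G\subset(1,a)^k$ of full measure, with the following properties.
\begin{itemize}
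\item[(I)] Let $Z\subset\T$ be closed, with $aZ\subset Z$ and upper box dimension at least $1/2$. Then there is $y\in\mathcal Y$ such that $Z$ contains a translate of $a^{-j}y$ for every $j\in\N_0$.
\item[(II)] For all $(\lambda_1,\ldots,\lambda_k)\in\mathcal G$ and $y\in\mathcal Y$, there are $i\leq k$ and $n\in\N_0$ such that $a^n\lambda_iy$ meets every open arc of length $4\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Erd\H os--Tur\'an inequality there are $h_0\in\N$ and $c_0>0$, depending only on $\epsilon$, such that points $z_1,\ldots,z_K\in\T$ meet every open arc of length $\epsilon$ whenever
\begin{equation}\label{ET}
\sum_{h=1}^{h_0}\Big|\frac1K\sum_ie(hz_i)\Big|^2\leq c_0.
\end{equation}
Fix integers $K\geq2h_0/c_0$ and $J$ with $a^{J/3}\geq2K$. Let $\mathcal Y$ be the set of $y\in[0,1]^K$ whose coordinates are pairwise at least $a^{-J}$ apart.

For (I), consider the tree of $a^J$-adic intervals meeting $Z$. Since the dimension exceeds $1/3$, for infinitely many $l$ some interval of length $a^{-Jl}$ has at least $2K$ children in the tree. Taking points in alternate children, we see that $Z$ contains a translate of $a^{-Jl}y^{(l)}$ with $y^{(l)}\in\mathcal Y$. By invariance, $Z$ contains a translate of $a^{-j}y^{(l)}$ for each $j\leq Jl$. Any limit point of the $y^{(l)}$ is as required.

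For (II), fix a power $g$ of $a$ with $g\geq\max(2h_0a^J/c_0,\,2/\epsilon,\,2)$. Let $y\in\mathcal Y$ and $z_i=\tau y_i$. As $\tau$ runs over an interval of length $g$, the mean of the left side of \eqref{ET} is at most $h_0(1/K+a^J/g)\leq c_0$. So every such interval contains a $\tau$ for which $\tau y$ meets every open arc of length $\epsilon$.

Call $\lambda\in[1,a]$ \emph{bad for $y$} if, for every $n\in\N_0$, the set $g^n\lambda y$ misses some open arc of length $4\epsilon$. This condition is closed in $(\lambda,y)$. Hence the set $\mathcal B\subset[1,a]^k$ of tuples whose coordinates are all bad for a common $y\in\mathcal Y$ is compact. It suffices to show that $\mathcal B$ is null for large $k$.

Given $N$, choose $O(g^{KN})$ points $y^0\in\mathcal Y$ so that each $y\in\mathcal Y$ is within $\epsilon g^{-N}/a$ of one of them in the maximum norm. If $\lambda$ is bad for $y$, then $g^n\lambda y^0$ misses an open arc of length $2\epsilon$ for each $n\leq N$. On the other hand, for $n\geq1$ every $g$-adic interval of length $g^{1-n}$ contains a $\lambda_0$ such that $g^n\lambda_0y^0$ meets every open arc of length $\epsilon$. This rules out the whole $g$-adic interval of length $g^{-1-n}$ containing $\lambda_0$, since $1/g\leq\epsilon/2$.

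Applying this for odd $n\leq N$, we find that the possible $\lambda$ for a given $y^0$ have measure at most $a(1-g^{-2})^{N/2}$. Therefore
\[
|\mathcal B|=O_k\big(g^{KN}(1-g^{-2})^{kN/2}\big),
\]
which tends to $0$ as $N\to\infty$ if $k$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{primes}}

Suppose that $x$ is irrational and that $a^{\N_0}b^Tx$ misses an open arc $U$ of length $4\epsilon$. Let $X$ be the closure of $a^{\N_0}x$. Then $X$ is infinite, $aX\subset X$, and $b^pX$ misses $U$ for every $p\in T$.

Take $k$ and $\mathcal G$ from Lemma \ref{generic}, and $k'$ from Theorem \ref{maynard}. Put $\vartheta=\log b/\log a$, which is irrational. For $f\in\N$ put
\[
\lambda(f)=b^fa^{-\lfloor f\vartheta\rfloor}=a^{\{f\vartheta\}}.
\]
The points of $(1,a)^{k'}$ all of whose $k$-element subtuples lie in $\mathcal G$ form a nonempty open set. The values of $\lambda$ on the multiples of $k'!$ are dense in $[1,a]$. So there is a set $\mathcal H$ of $k'$ multiples of $k'!$ such that $(\lambda(f))_{f\in F}\in\mathcal G$ for every $k$-element set $F\subset\mathcal H$. The set $\mathcal H$ is admissible.

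Let $N$ run over the denominators of the convergents of $\vartheta$. By Theorem \ref{maynard} and the pigeonhole principle, there is a $k$-element set $F\subset\mathcal H$ such that
\[
T_F=\{m\in\N:m+F\subset T\}
\]
has $N^{1-o(1)}$ elements in $[N,2N)$ for infinitely many such $N$. For these elements the points $m\vartheta$ are $1/(2N)$-separated mod 1. Let $Z$ be the closure of $\bigcup_{m\in T_F}b^mX$. Then $aZ\subset Z$, and $b^fZ$ misses $U$ for every $f\in F$.

The set $X-X$ is closed, is invariant under $\times a$, and contains arbitrarily small positive numbers. By compactness there is $d\in[a^{-3},a^{-2}]$ such that $da^{-j}\in X-X$ for all $j\in\N_0$. Hence $Z-Z$ contains $d\lambda(m)$ for every $m\in T_F$. It follows that $Z-Z$ has upper box dimension $1$, and so $Z$ has upper box dimension at least $1/2$.

Take $y$ from part (I) of Lemma \ref{generic}. By part (II) there are $f\in F$ and $n\in\N_0$ such that $a^n\lambda(f)y$ meets every open arc of length $4\epsilon$. The set $Z$ contains a translate of $a^{-\lfloor f\vartheta\rfloor}y$. Multiplying by $a^nb^f$, we see that $b^fZ$ contains a translate of $a^n\lambda(f)y$. Thus $b^fZ$ meets $U$, a contradiction. \qed

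\appendix
\section{Calculation for Example \ref{example}}

Assume that $a<b$ and $K\geq2\log(ab)/\log a$. Let $c_1<c_2<\cdots$ list the numbers $a^N$, $b^N$, $(ab)^N$ for $N=K,K^2,\ldots$. There is $\kappa>0$, depending only on $a$ and $b$, such that $c_{i+1}\geq c_i^{1+2\kappa}$ for all $i$.

For large $i$, each component of $\{x:\|c_ix\|\leq c_i^{-\kappa}\}$ therefore contains at least two components of the next such set. So uncountably many $x$ satisfy $\|c_ix\|\leq c_i^{-\kappa}$ for all large $i$. Choose an irrational one.

Let $n,m\in S$ lie in the $k$th and $l$th blocks of $S$, and put $N=K^{\max(k,l)}$. Then $a^nb^m=c_ig$, where $c_i\in\{a^N,b^N,(ab)^N\}$ and $g$ is a positive integer with $g\leq(ab)^{(\epsilon+2/K)N}$. For large $N$ this gives
\[
\|a^nb^mx\|\leq(ab)^{(\epsilon+2/K)N}a^{-\kappa N}.
\]
If $\epsilon$ is small and $K$ is large, the right side tends to $0$ as $n+m\to\infty$.

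\end{document}
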